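\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\rw}{\operatorname{rw}}
\newcommand{\bw}{\operatorname{bw}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{The Excluded Vertex-Minors and Pivot-Minors\\
for Rank-Width Have Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the excluded vertex-minors for rank-width at most $k$ have
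$O(k^4)$ vertices and that the excluded pivot-minors have $O(k^5)$ vertices.
The best previous bound was of order $6^k$. We also show that there are
excluded vertex-minors on $\Omega(k^3)$ vertices, so the first bound is
optimal up to a factor $O(k)$.

The proof represents the connectivity inside a small side of a tangle by a
space of functions of dimension at most $k$, and then counts dimensions in a
tensor product with the isotropic system of the graph. It works over every
field and bounds the representable excluded minors for matroid branch-width
$k$ by $O(k^5)$. Representability cannot be dropped: we construct excluded
minors for matroid branch-width of exponential size.
\end{abstract}

\section{Introduction}

The rank-width of a graph, defined by Oum and Seymour~\cite{OS}, cannot
increase when we pass to a vertex-minor or a pivot-minor~\cite{Oum05}.
The graphs of rank-width at most $k$ are therefore described by their
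\emph{excluded vertex-minors}, and also by their \emph{excluded
pivot-minors}: the graphs of rank-width more than $k$ that are minimal in the
respective order. Every excluded vertex-minor is an excluded pivot-minor.
This paper concerns the number of vertices of these graphs.

Geelen, Gerards, Robertson, and Whittle~\cite{GGRW} showed that an excluded
minor for the matroids of branch-width at most $k+1$ has at most
$(6^{k+1}-1)/5$ elements. Oum~\cite{Oum05} obtained the same bound for the
excluded pivot-minors for rank-width at most $k$. He later lowered it to
$(3.5\cdot6^k-1)/5$ for $k\ge2$, and to $16$ for $k=2$~\cite{Oum23}.
Recently he settled the case $k=2$ by a computer search~\cite{Oum26}. Up to
equivalence there are $25$ excluded vertex-minors, the largest on $10$
vertices, and $609$ excluded pivot-minors, the largest on $12$. To our
knowledge, no bound of order less than $6^k$ was known for general $k$.

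As in \cite{GGRW,Oum05}, we first bound the size of a set $X$ that is the
small side of a cut of rank at most $k$. Those papers cover all but one
element of $X$ by six sets of smaller cut-rank and apply induction, which is
the source of the factor $6^k$. We use such covers for all elements of $X$ at
once. We construct a space of functions on $X$, of dimension at most $k$, in
which each covering set is annihilated by a function that is nonzero at the
uncovered element. Products of six of these functions isolate single
elements, and this already gives $\abs X=O(k^6)$. The idea of bounding a
family by such products goes back to Lov\'asz~\cite{Lovasz}. Kratsch and
Wahlstr\"om~\cite{KW} applied it to cuts in graphs, and our space of
functions plays the part of their gammoids. To lower the exponent, we then
minimize a version of the cut-rank function defined on families of subspaces.

Our main theorem gives the resulting bounds.

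\begin{theorem}\label{thm:main}
Let $k\ge1$.
\begin{enumerate}[label=\rm(\roman*)]
\item Every excluded vertex-minor for rank-width at most $k$ has at most
\[k^2(k+1)(k+2)+1\] vertices.
\item Every excluded pivot-minor for rank-width at most $k$ has at most
\[\tfrac14k^2(k+1)(k+2)(k+3)+1\] vertices.
\end{enumerate}
\end{theorem}

Both bounds improve on \cite{Oum23} for every $k\ge4$; for $k\le3$ the earlier
results are stronger. For $k=0,1,2$ the true maxima are $2,5,10$ for
vertex-minors and $2,6,12$ for pivot-minors. These values suggest quadratic
growth, but the growth is at least cubic.

\begin{theorem}\label{thm:lower}
For every $k\ge4$, some excluded vertex-minor for rank-width at most $k$ has
at least $\binom{\lfloor k/2\rfloor+1}{3}$ vertices.
\end{theorem}

For matroids, the order of growth depends on representability. The second
part of the next theorem shows that the bound of \cite{GGRW} is best possible
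apart from the base of the exponential.

\begin{theorem}\label{thm:matroid}
Let $k\ge1$, and consider the excluded minors for the class of matroids of
branch-width at most $k+1$.
\begin{enumerate}[label=\rm(\roman*)]
\item Each of them that is representable over some field has at most
$\tfrac14k^2(k+1)(k+2)(k+3)+1$ elements.
\item If $k$ is sufficiently large, then one of them has at least $1.2^k$
elements.
\end{enumerate}
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

We write $Z+v$ for $Z\cup\{v\}$ and $Z-v$ for $Z\setminus\{v\}$.

\paragraph{Branch-width and tangles.}
A \emph{branch-decomposition} of a finite set $V$ with $\abs V\ge2$ is a
subcubic tree with leaf set $V$. Deleting an edge partitions $V$ into two
sets, and both are said to be \emph{displayed}. Every displayed set with at
least two elements is the disjoint union of two displayed sets. For a
symmetric submodular function $f$ on $2^V$, let $\bw(f)$ be the least $k$ for
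which some branch-decomposition has $f(Z)\le k$ for all displayed $Z$; put
$\bw(f)=0$ if $\abs V\le1$.

The \emph{cut-rank} $\rho_G(Z)$ of a vertex set $Z$ of a simple graph $G$ is
the rank over $\F_2$ of the $Z\times(V(G)\setminus Z)$ submatrix of the
adjacency matrix, and $\rw(G)=\bw(\rho_G)$. A matroid $M$ on $V$ with rank
function $r$ has connectivity function
$\lambda_M(Z)=r(Z)+r(V\setminus Z)-r(V)$ and branch-width $\bw(\lambda_M)+1$.

A \emph{tangle of order $k+1$} for $f$ is a family $\cT$ of sets $Z\subseteq V$
with $f(Z)\le k$ such that
\begin{enumerate}[label=\rm(T\arabic*)]
\item if $f(Z)\le k$, then $Z\in\cT$ or $V\setminus Z\in\cT$;
\item no three members of $\cT$, distinct or not, have union $V$;
\item $V-v\notin\cT$ for all $v\in V$.
\end{enumerate}

\begin{theorem}[Robertson and Seymour~\cite{RS}]\label{thm:duality}
Let $k\ge1$, and let $f$ be an integer-valued symmetric submodular function
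on $2^V$ with $0\le f(Z)\le\abs Z$ for all $Z$. If $\bw(f)>k$, then $f$ has a
tangle of order $k+1$.
\end{theorem}

Such a tangle contains all sets of size at most one. By (T1) and (T2), it
also contains every set $Z$ with $f(Z)\le k$ that lies in the union of two of
its members.

\paragraph{Isotropic systems.}
We use the isotropic systems of Bouchet~\cite{Bouchet87}, over an arbitrary
field $\F$. Give $K=\F^2$ the form $\langle(x,z),(x',z')\rangle=xz'-zx'$, and
give $K^V$ the form $\langle a,b\rangle=\sum_{v\in V}\langle a(v),b(v)\rangle$.
A \emph{line} is a one-dimensional subspace of $K$. An \emph{isotropic
system} on $V$ is a subspace $L\subseteq K^V$ with $L=L^\perp$. For
$Z\subseteq V$, put
\[
 L_Z=\{a\in L:\supp a\subseteq Z\},\qquad \rho(Z)=\abs Z-\dim L_Z .
\]
Since $L_Z$ is totally isotropic in $K^Z$, we have $0\le\rho(Z)\le\abs Z$. The
function $\rho$ is submodular, because $L_A\cap L_B=L_{A\cap B}$ and
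$L_A+L_B\subseteq L_{A\cup B}$. The projection of $L$ to $K^Z$ has kernel
$L_{V\setminus Z}$, and its image is the orthogonal complement of $L_Z$ in
$K^Z$; comparing dimensions gives $\rho(Z)=\rho(V\setminus Z)$. Consequently
\begin{equation}\label{eq:posi}
 \rho(A\setminus B)+\rho(B\setminus A)\le\rho(A)+\rho(B).
\end{equation}
For $v\notin Z$ we have $\rho(Z+v)\le\rho(Z)+1$, with equality if and only if
$L_{Z+v}=L_Z$.

For $v\in V$, a subspace $\tau$ of $K$, and $Z\subseteq V-v$, put
\[
 L_Z^{v,\tau}=\{a\in L_{Z+v}:a(v)\in\tau\},\qquad
 \rho^{v,\tau}(Z)=\abs Z-\dim L_Z^{v,\tau}.
\]
A line $\tau$ is \emph{$k$-reducing at $v$} if $V-v$ has a
branch-decomposition in which $\rho^{v,\tau}(Z)\le k$ for every displayed set
$Z$.

\paragraph{Vertex-minors and pivot-minors.}
The \emph{local complementation} $G*v$ arises from $G$ by complementing the
subgraph induced on the neighbors of $v$. \emph{Pivoting} an edge $uv$
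produces $G*v*u*v$. A \emph{vertex-minor}, respectively a \emph{pivot-minor},
of $G$ is an induced subgraph of a graph obtained from $G$ by local
complementations, respectively by pivots. It is \emph{proper} if it has fewer
vertices than $G$.

If $G$ has adjacency matrix $A$, then $L(G)=\{(x,xA):x\in\F_2^{V(G)}\}$ is an
isotropic system. Directly from the definitions, $\rho=\rho_G$, and
$\rho^{v,\tau}=\rho_{G\setminus v}$ for the line $\tau$ spanned by $(0,1)$.
The system $L(G*w)$ is obtained from $L(G)$ by applying $(x,z)\mapsto(x+z,z)$
at $w$ and $(x,z)\mapsto(x,x+z)$ at each neighbor of $w$~\cite{Bouchet88}.
Hence local complementation preserves cut-rank. Moreover, for an edge $uv$,
the functions $\rho^{v,\tau}$ for the lines spanned by $(0,1)$, $(1,1)$, and
$(1,0)$ are the cut-rank functions of
\begin{equation}\label{eq:reductions}
 G\setminus v,\qquad (G*v)\setminus v,\qquad (G*v*u*v)\setminus v,
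\end{equation}
respectively.

\paragraph{Represented matroids.}
Let $C\subseteq\F^V$ be the row space of a matrix representing a matroid $M$.
Then $L(M)=\{(x,z):x\in C,\ z\in C^\perp\}$ is an isotropic system. Here
$\dim L_Z=(r(V)-r(V\setminus Z))+(\abs Z-r(Z))$, so $\rho=\lambda_M$. Deleting
$v$ punctures $C$ and shortens $C^\perp$ at $v$, and contracting $v$ does the
reverse. So if $v$ is neither a loop nor a coloop, that is, if
$L_{\{v\}}=0$, then $\rho^{v,\tau}$ equals $\lambda_{M\setminus v}$ and
$\lambda_{M/v}$ for the lines spanned by $(1,0)$ and $(0,1)$, respectively.

\paragraph{Independent transversals.}
We need the deficiency form of Rado's theorem.

\begin{theorem}[Rado~\cite{Rado}; see {\cite[Section 11.2]{Oxley}}]\label{thm:rado}
Let $(S_u)_{u\in I}$ be a finite family of finite nonempty subsets of a vector
space. The largest dimension spanned by vectors $s_u\in S_u$, one for each
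$u\in I$, is
\[
 \min_{J\subseteq I}\Bigl(\dim\operatorname{span}\bigcup_{u\in J}S_u
 +\abs{I\setminus J}\Bigr).
\]
\end{theorem}

\section{Covering a small side}\label{sec:cover}

In this section and the next, $L$ is an isotropic system on $V$ over an
infinite field $\F$, and $X$ is a fixed subset of $V$.

\subsection{Linked sets and hulls}

A set $Y\subseteq X$ is \emph{linked} if $\rho(Y')\ge\rho(Y)$ whenever
$Y\subseteq Y'\subseteq X$. Let $Z\subseteq X$. By submodularity, the sets
minimizing $\rho$ among all sets between $Z$ and $X$ are closed under
intersection. We denote the smallest of them by $\hull(Z)$. It has the
following properties.
\begin{enumerate}[label=\rm(H\arabic*)]
\item $\hull(Z)$ is linked, and $\rho(Z')>\rho(\hull(Z))$ whenever
$Z\subseteq Z'\subsetneq\hull(Z)$.
\item Every linked set containing $Z$ contains $\hull(Z)$.
\end{enumerate}
The first is immediate. For the second, let $Y\supseteq Z$ be linked and let
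$P=\hull(Z)$. Then $\rho(P\cap Y)\le\rho(P)+\rho(Y)-\rho(P\cup Y)\le\rho(P)$,
so $P\cap Y=P$ by (H1).

Let $v\in X$ and let $\tau$ be a subspace of $K$. A set $Z\subseteq X-v$ is
\emph{$\tau$-confined at $v$} if
\[
 a(v)\in\tau\quad\text{for all }a\in L_{\hull(Z+v)}.
\]
It is \emph{free at $v$} if this holds with $\tau=0$. By (H2), both properties
pass to subsets.

\begin{lemma}[Absorption]\label{lem:absorb}
Suppose that $Z\subseteq X-v$ is not $\tau$-confined at $v$, and let
$Y=\hull(Z+v)$. Then $\rho(A\cup Y)\le\rho^{v,\tau}(A)$ whenever
$Z\subseteq A\subseteq V-v$.
\end{lemma}

\begin{proof}
Let $Z'=A\cap Y$, so that $Z\subseteq Z'\subseteq Y-v$. We claim that
\[
 \dim L^{v,\tau}_{Z'}\le\abs{Z'}-\rho(Y).
\]
If $Z'+v\ne Y$, then $\rho(Z'+v)\ge\rho(Y)+1$ by (H1), and the bound holds even
for $L_{Z'+v}$. If $Z'+v=Y$, then $L_Y$ has dimension $\abs{Z'}+1-\rho(Y)$, and
$L^{v,\tau}_{Z'}$ is a proper subspace of it because $Z$ is not
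$\tau$-confined. This proves the claim.

The subspaces $L^{v,\tau}_A$ and $L_Y$ of $L_{A\cup Y}$ intersect in
$L^{v,\tau}_{Z'}$. Therefore
\begin{align*}
 \dim L_{A\cup Y}
 &\ge\bigl(\abs A-\rho^{v,\tau}(A)\bigr)+\bigl(\abs Y-\rho(Y)\bigr)
   -\bigl(\abs{Z'}-\rho(Y)\bigr)\\
 &=\abs{A\cup Y}-\rho^{v,\tau}(A).\qedhere
\end{align*}
\end{proof}

\begin{lemma}[Three confined sets]\label{lem:three}
Let $k\ge1$, and suppose that $X$ belongs to a tangle $\cT$ of order $k+1$ for
$\rho$. If a line $\tau$ is $k$-reducing at $v\in X$, then $X-v$ is the union
of three sets that are $\tau$-confined at $v$.
\end{lemma}

\begin{proof}
Fix a branch-decomposition of $V-v$ showing that $\tau$ is $k$-reducing. For a
displayed set $A$, write $\bar A=(V-v)\setminus A$. Call $A$ \emph{heavy} if
$A\cap X$ is not $\tau$-confined at $v$.

Let $A$ be heavy and let $Y=\hull((A\cap X)+v)$. For every displayed set
$C\subseteq\bar A$, Lemma~\ref{lem:absorb} gives
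\[
 \rho(C\setminus Y)=\rho(\bar C\cup Y)\le\rho^{v,\tau}(\bar C)\le k.
\]
Each such $C$ is a singleton or a union of two smaller displayed sets, so
$C\setminus Y\in\cT$ by induction on $\abs C$. Taking $C=\bar A$, we conclude
that $\bar A\setminus X$ lies in a member of $\cT$.

If $A$ were a singleton, then this member, $A$, and $X$ would violate (T2).
If $\bar A$ were also heavy, then $A\setminus X$ would lie in a member of
$\cT$ as well, and again (T2) would fail. So a heavy set has at least two
elements, and its complement in $V-v$ is not heavy.

If there is a heavy set, choose a minimal one, $A$, and write it as the
disjoint union of displayed sets $A_1,A_2$. Then $A_1\cap X$, $A_2\cap X$, and
$\bar A\cap X$ are as required. If there is none, then $A\cap X$ and
$\bar A\cap X$ suffice for any displayed set $A$.
\end{proof}

\subsection{Comparing two lines}

\begin{lemma}[Crossing]\label{lem:cross}
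Let $v\in X$ and let $\tau,\sigma$ be distinct lines. Let $A$ be
$\tau$-confined and $B$ be $\sigma$-confined at $v$, and suppose that $A+v$
and $B+v$ are linked. Then $A\cap B$ is free at $v$, and so is at least one of
$A\setminus B$ and $B\setminus A$.
\end{lemma}

\begin{proof}
The first assertion holds because $\tau\cap\sigma=0$. For the second, put
\[
 P=\hull((A\setminus B)+v),\qquad Q=\hull((B\setminus A)+v).
\]
By (H2), $P\subseteq A+v$ and $Q\subseteq B+v$. Suppose that there are
$a\in L_P$ and $b\in L_Q$, both nonzero at $v$. Then $a(v)$ spans $\tau$ and
$b(v)$ spans $\sigma$, so $\langle a(v),b(v)\rangle\ne0$. Since
$\langle a,b\rangle=0$, the set $P\cap Q$ has an element other than $v$. Hence
\[
 (A\setminus B)+v\subseteq(P\setminus Q)+v\subsetneq P,
\]
and (H1) gives $\rho((P\setminus Q)+v)>\rho(P)$. In the same way
$\rho((Q\setminus P)+v)>\rho(Q)$, and therefore $\rho(Q\setminus P)\ge\rho(Q)$.

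On the other hand, $\rho(Q-v)\le\rho(Q)$ because $b(v)\ne0$. Applying
\eqref{eq:posi} to $P$ and $Q-v$, we obtain
\[
 \rho((P\setminus Q)+v)+\rho(Q\setminus P)\le\rho(P)+\rho(Q),
\]
a contradiction.
\end{proof}

A \emph{$\tau$-side of $v$} is a linked set $Y$ containing $v$ such that
$a(v)\in\tau$ for all $a\in L_Y$. We say that a line $\tau$ has \emph{cost at
most $d$ at $v$} if $X$ is the union of a $\tau$-side of $v$ and $d$ sets, not
necessarily distinct, that are free at $v$.

\begin{lemma}[Cost]\label{lem:cost}
Let $k\ge1$, and suppose that $X$ belongs to a tangle of order $k+1$ for
$\rho$. Let $\tau,\sigma$ be distinct lines that are $k$-reducing at $v\in X$.
Then both have cost at most $4$ at $v$, and at least one has cost at most $3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:three}, $X-v=A_1\cup A_2\cup A_3=B_1\cup B_2\cup B_3$, where
each $A_i$ is $\tau$-confined and each $B_j$ is $\sigma$-confined at $v$.
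Replace $A_i$ by $\hull(A_i+v)-v$, and do the same for $B_j$. Then each
$A_i+v$ is a $\tau$-side, each $B_j+v$ is a $\sigma$-side, and
Lemma~\ref{lem:cross} applies to all nine pairs $(A_i,B_j)$.

If for some $i$ all three sets $B_j\setminus A_i$ are free, then they cover $X$
together with $A_i+v$, and $\tau$ has cost at most $3$. Otherwise, for each $i$
there is $j$ such that $A_i\setminus B_j$ is free. Then $A_i$ is the union of
the two free sets $A_i\setminus B_j$ and $A_i\cap B_j$. Using this for $A_2$
and $A_3$, we see that $\tau$ has cost at most $4$. By symmetry, so does
$\sigma$.

After exchanging $\tau$ and $\sigma$ if necessary, $A_i\setminus B_j$ is free
for at least five of the nine pairs. Two of these pairs have the same $j$, so
we may assume that $A_2\setminus B_1$ and $A_3\setminus B_1$ are free. These
two sets cover $(X-v)\setminus(A_1\cup B_1)$. If $A_1\setminus B_1$ is free,
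then adding it and $B_1+v$ shows that $\sigma$ has cost at most $3$. Otherwise
$B_1\setminus A_1$ is free, and adding it and $A_1+v$ shows that $\tau$ has
cost at most $3$.
\end{proof}

\section{Counting the elements of a small side}\label{sec:count}

We keep the notation of Section~\ref{sec:cover} and put $m=\rho(X)$.

\subsection{Functions that vanish on free sets}

\begin{lemma}[Representation]\label{lem:rep}
There is a subspace $\cH\subseteq\F^X$ of dimension $m$ with the following
property. Whenever $v\in X$ and $Z$ is free at $v$, some $h\in\cH$ vanishes on
$Z$ and has $h(v)\ne0$.
\end{lemma}

\begin{proof}
For $p\in K^X$, define a linear map $s_p\colon L_X\to\F^X$ by
$s_p(a)(u)=\langle a(u),p(u)\rangle$. We claim that $p$ can be chosen so that,
for every linked set $Y$,
\begin{equation}\label{eq:support}
 a\in L_X\ \text{ and }\ \supp s_p(a)\subseteq Y
 \quad\Longrightarrow\quad a\in L_Y.
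\end{equation}
Fix a linked set $Y$. Condition \eqref{eq:support} says that the functionals
$a\mapsto\langle a(u),p(u)\rangle$, for $u\in X\setminus Y$, span the dual of
$L_X/L_Y$. Let $S_u$ consist of the functionals given by $p(u)=(1,0)$ and
$p(u)=(0,1)$. Let $J\subseteq X\setminus Y$ and $Y'=X\setminus J$. The common
kernel of $\bigcup_{u\in J}S_u$ is $L_{Y'}/L_Y$, so the term for $J$ in
Theorem~\ref{thm:rado} is
\[
 \dim L_X-\dim L_{Y'}+\abs{Y'\setminus Y}
 =\dim(L_X/L_Y)+\rho(Y')-\rho(Y)\ge\dim(L_X/L_Y).
\]
Thus some $p$ satisfies \eqref{eq:support} for $Y$. It follows that
\eqref{eq:support} holds for $Y$ outside the zero set of a nonzero polynomial
in the entries of $p$, namely a suitable determinant. There are finitely many
linked sets and $\F$ is infinite, so the claim follows.

The empty set is linked, so $s_p$ is injective. Let $\cH$ be the orthogonal
complement of $s_p(L_X)$ for the standard bilinear form on $\F^X$. Its
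dimension is $\abs X-\dim L_X=m$.

Suppose that $Z\subseteq X-v$ and that every $h\in\cH$ vanishing on $Z$ also
vanishes at $v$. Taking orthogonal complements, we find that the indicator
function of $v$ lies in $s_p(L_X)+\F^Z$. So some $a\in L_X$ satisfies
$v\in\supp s_p(a)\subseteq Z+v$. Then $a(v)\ne0$, and $a\in L_{\hull(Z+v)}$ by
\eqref{eq:support}. Hence $Z$ is not free at $v$.
\end{proof}

\subsection{Families of subspaces}

If a space of functions on $X$ contains the indicator function of every
element, then its dimension bounds $\abs X$. The next lemma shows that, at the
price of a factor $m$, functions supported on sides are enough.

\begin{lemma}[Counting]\label{lem:count}
Let $\cU$ be a subspace of $\F^X$. Suppose that for every $v\in X$ there are
two distinct lines $\tau$ with the following property: some $f\in\cU$ has
$f(v)\ne0$ and has its support in a $\tau$-side of $v$. Then
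$\abs X\le m\dim\cU$.
\end{lemma}

\begin{proof}
Let $E$ be the dual of $\cU$, let $D=\dim E$, and let $e_u\in E$ be evaluation
at $u\in X$. We regard each $f\in\cU$ as a functional on $E$, so that
$f(e_u)=f(u)$. For a family $\bE=(E_u)_{u\in X}$ of subspaces of $E$, put
\begin{align*}
 L(\bE)&=\{a\in L_X\otimes E: a(u)\in K\otimes E_u\text{ for all }u\in X\},\\
 \rho(\bE)&=\sum_{u\in X}\dim E_u-\dim L(\bE).
\end{align*}
Sums and intersections of families are taken at each $u$ separately. Since
$L(\bE)\cap L(\bE')=L(\bE\cap\bE')$ and $L(\bE)+L(\bE')\subseteq L(\bE+\bE')$,
we have
\begin{equation}\label{eq:submod}
 \rho(\bE\cap\bE')+\rho(\bE+\bE')\le\rho(\bE)+\rho(\bE').
\end{equation}
Call a family \emph{admissible} if $e_u\in E_u$ for all $u$. Choose an
admissible family $\bE$ with $\rho(\bE)$ minimum and, subject to this, with
$\sum_u\dim E_u$ minimum. Comparing it with the constant family $(E)_{u\in X}$
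gives $\rho(\bE)\le mD$. It remains to prove that $\rho(\bE)\ge\abs X$.

We first show that if a nonzero $f\in\cU$ has its support in a linked set $Y$,
then
\begin{equation}\label{eq:layer}
 (\mathrm{id}\otimes f)(a)\in L_Y\quad\text{for all }a\in L(\bE).
\end{equation}
For $Y'\subseteq X$, let $\bW(Y')$ be the family that equals $E$ on $Y'$ and
$\ker f$ on $X\setminus Y'$. For any $e\in E\setminus\ker f$ we have
$L(\bW(Y'))=(L_X\otimes\ker f)\oplus(L_{Y'}\otimes e)$, and so
\[
 \rho(\bW(Y'))=(D-1)m+\rho(Y').
\]
Now $\bE+\bW(Y)=\bW(Y')$ for some $Y'\supseteq Y$. As $Y$ is linked, this
gives $\rho(\bE+\bW(Y))\ge\rho(\bW(Y))$, and \eqref{eq:submod} yields
$\rho(\bE\cap\bW(Y))\le\rho(\bE)$. The family $\bE\cap\bW(Y)$ is admissible
because $f$ vanishes outside $Y$. By the choice of $\bE$, it equals $\bE$.
Thus $E_u\subseteq\ker f$ for all $u\in X\setminus Y$, which proves
\eqref{eq:layer}.

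Fix $v\in X$. Let $\tau,\sigma$ be the two lines in the hypothesis, and let
$f,g\in\cU$ be the corresponding functions. Choose $p_v\in\tau$ and
$q_v\in\sigma$ with $\langle p_v,q_v\rangle=1$, and put
\[
 P_v=E_v\cap\ker g,\qquad Q_v=E_v\cap\ker f .
\]
Both spaces have dimension $\dim E_v-1$, because $f$ and $g$ are nonzero on
$e_v\in E_v$. For $a\in L(\bE)$, write $a(v)=p_v\otimes x+q_v\otimes y$ with
$x,y\in E_v$. By \eqref{eq:layer} and the definition of a $\tau$-side,
$f(x)p_v+f(y)q_v\in\tau$, so $f(y)=0$. Similarly $g(x)=0$. As this holds for
every $v$, the space $L(\bE)$ is contained in
\[
 N=\bigoplus_{v\in X}\bigl((p_v\otimes P_v)\oplus(q_v\otimes Q_v)\bigr).
\]

Choose a bilinear form $\beta$ on $E$ whose restrictions to $P_v\times Q_v$
and $Q_v\times P_v$ are nonsingular for all $v$. This is possible over an
infinite field, since each requirement excludes only the zeros of a nonzero
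polynomial. Consider the bilinear form
$\langle\cdot,\cdot\rangle\otimes\beta$ on $K^X\otimes E$. It vanishes
identically on $L_X\otimes E$. Its restriction to $N$ is block diagonal, with
blocks
\[
 \begin{pmatrix}0&\beta|_{P_v\times Q_v}\\-\beta|_{Q_v\times P_v}&0\end{pmatrix},
\]
and so is nonsingular. A subspace on which a nonsingular bilinear form
vanishes has at most half the total dimension. Hence
$\dim L(\bE)\le\sum_{v\in X}(\dim E_v-1)$, that is, $\rho(\bE)\ge\abs X$.
\end{proof}

\section{The upper bounds}\label{sec:upper}

\begin{proposition}\label{prop:upper}
Let $k\ge1$, and let $L$ be an isotropic system on $V$, over any field, with
$\bw(\rho)>k$. Suppose that at every element at least two lines are
$k$-reducing. Let $d=3$ if at every element at least three lines are
$k$-reducing, and let $d=4$ otherwise. Then
\[
 \abs V\le6k\binom{k+d-1}{d}+1.
\]
\end{proposition}

\begin{proof}
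Extending the field changes neither $\rho$ nor the functions $\rho^{v,\tau}$,
so we may assume that $\F$ is infinite. By Theorem~\ref{thm:duality}, $\rho$
has a tangle $\cT$ of order $k+1$. Put $b=k\binom{k+d-1}{d}$.

We first prove that $\abs X\le b$ for every nonempty $X\in\cT$. Let $\cH$ be
given by Lemma~\ref{lem:rep}, and let $\cU$ be the span of all pointwise
products of $d$ members of $\cH$. Since $\dim\cH\le k$, we have
$\dim\cU\le\binom{k+d-1}{d}$.

Let $v\in X$. By Lemma~\ref{lem:cost}, all $k$-reducing lines at $v$ have cost
at most $4$, and all but at most one have cost at most $3$. So two lines have
cost at most $d$. Let $\tau$ be either of them, and write
$X=Y\cup Z_1\cup\dots\cup Z_d$, where $Y$ is a $\tau$-side of $v$ and each
$Z_i$ is free at $v$. Choose $h_i\in\cH$ vanishing on $Z_i$ with $h_i(v)\ne0$.
The product $h_1\cdots h_d\in\cU$ is nonzero at $v$ and has its support in
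$Y$. Lemma~\ref{lem:count} now gives $\abs X\le\rho(X)\dim\cU\le b$.

The rest of the proof follows \cite{GGRW,Oum05}. Suppose that $\abs V-1>6b$.
Choose $v\in V$ and distinct lines $\tau,\sigma$ that are $k$-reducing at $v$.
A branch-decomposition has an edge with at least a third of the leaves on each
side. Hence there are partitions $(A,A')$ and $(B,B')$ of $V-v$ into sets of
size more than $2b$, with $\rho^{v,\tau}\le k$ on $A,A'$ and
$\rho^{v,\sigma}\le k$ on $B,B'$. The subspaces $L_A^{v,\tau}$ and
$L_B^{v,\sigma}$ of $L_{(A\cup B)+v}$ intersect in $L_{A\cap B}$. Therefore
\begin{align*}
 \rho(A\cap B)+\rho(A'\cap B')&=\rho(A\cap B)+\rho((A\cup B)+v)\\
 &\le\rho^{v,\tau}(A)+\rho^{v,\sigma}(B)+1\le2k+1.
\end{align*}
So one of $A\cap B$ and $A'\cap B'$ has $\rho\le k$. Its complement has more
than $b$ elements and thus is not in $\cT$. By (T1), the set itself is in
$\cT$, and it has at most $b$ elements. Likewise, one of $A\cap B'$ and
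$A'\cap B$ has at most $b$ elements. The union of these two sets is one of
$A,A',B,B'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be an excluded vertex-minor or an excluded pivot-minor. It has no
isolated vertex, since deleting one does not change the rank-width. In the
first case all three graphs in \eqref{eq:reductions} have rank-width at most
$k$, so three lines are $k$-reducing at each vertex. In the second case the
first and third graphs do, so at least two lines are. Apply
Proposition~\ref{prop:upper} to $L(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}\,\textup{(i)}]
An excluded minor $M$ has no loops or coloops, and $\bw(\lambda_M)>k$. For each
element $v$, both $\bw(\lambda_{M\setminus v})$ and $\bw(\lambda_{M/v})$ are at
most $k$. Apply Proposition~\ref{prop:upper} to $L(M)$.
\end{proof}

\section{The lower bounds}\label{sec:lower}

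Both constructions use matroids whose rank is close to their branch-width.
For these, branch-width reduces to a covering problem.

\begin{lemma}[Three covering sets]\label{lem:cover}
Let $k\ge1$, and let $M$ be a matroid on $V$ with rank function $r$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $V$ is neither a union of two nonspanning sets nor a union of three
sets of rank at most $k$, then $\bw(\lambda_M)>k$.
\item Let $V'\subseteq V$ be a union of three sets of rank at most $k$. If $f$
is a symmetric submodular function on $2^{V'}$ with $f\le r$, then
$\bw(f)\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Note that $r(V)>k$. Suppose that $\lambda_M\le k$ on all displayed sets of
some branch-decomposition. Of two complementary displayed sets, at least one
is spanning. The rank of the other then equals its value under $\lambda_M$, and
so is at most $k$. A minimal spanning displayed set is not a singleton. It is
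therefore the union of two displayed sets of rank at most $k$, and its
complement also has rank at most $k$. This contradicts the hypothesis.

(b) Partition $V'$ into at most three nonempty sets of rank at most $k$. Take
a rooted binary tree on each part, and join the roots to a common node if
there is more than one part. Every edge has a side contained in one part.
\end{proof}

\subsection{Excluded vertex-minors of cubic size}

The construction forces one vertex for each triple of blocks of coordinates.
A related cubic lower bound, for witnessing sets of tangles, is due to
Seibt~\cite{Seibt}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $t=\lfloor k/2\rfloor+1$, and write $\F_2^{k+2}=U_1\oplus\dots\oplus U_t$
with $\dim U_i\ge2$ for all $i$. Call the spaces $U_i$ \emph{blocks}. Let $V$
be the set of nonzero vectors that lie in a sum of at most three blocks, and
let $M$ be the binary matroid on $V$. We verify the hypotheses of
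Lemma~\ref{lem:cover}(a).

Given two proper subspaces of $\F_2^{k+2}$, choose for each a block that it
does not contain. The sum of these blocks is not a union of two proper
subspaces of itself, so the given subspaces do not cover $V$.

Now suppose that $V\subseteq W_1\cup W_2\cup W_3$ for subspaces $W_i$ of
dimension at most $k$. A \emph{test space} is a sum of at most three blocks
that is contained in no $W_i$. Clearly a test space exists. Let $U$ be any
test space. It is the union of its proper subspaces $U\cap W_i$. Choose
nonzero functionals $f_i$ on $U$ vanishing on $U\cap W_i$. Their kernels cover
$U$, so $f_1,f_2,f_3$ are distinct and $f_1+f_2+f_3=0$. The set
$\ker f_1\setminus\ker f_2$ spans $\ker f_1$ and avoids $W_2\cup W_3$, so
$U\cap W_1=\ker f_1$. Thus $W_1$ meets every test space in a hyperplane.

The map $(f_1,f_2)\colon U\to\F_2^2$ is surjective, and it remains so on a sum
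$U'$ of at most two blocks of $U$. Then $U'$ is a test space, so
$\dim(U'+W_1)=\dim W_1+1\le k+1$. Choose a block
$U_j\not\subseteq U'+W_1$. Then $U'+U_j$ is a test space which $W_1$ meets in
codimension at least two, a contradiction. Hence $\bw(\lambda_M)>k$.

Let $G$ be a fundamental graph of $M$. It has vertex set $V$ and satisfies
$\rho_G=\lambda_M$~\cite{Oum05}. So $\rw(G)>k$, and $G$ has a vertex-minor $H$
that is an excluded vertex-minor for rank-width at most $k$. For
$Z\subseteq V(H)$ we have $\rho_H(Z)\le\rho_G(Z)\le r(Z)$.

The vectors with zero component in a given block have rank at most $k$. By
Lemma~\ref{lem:cover}(b), for each triple of blocks some vertex of $H$ has
nonzero components in all three. No member of $V$ serves two different
triples, so $\abs{V(H)}\ge\binom t3$.
\end{proof}

\subsection{Excluded minors of exponential size}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}\,\textup{(ii)}]
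Let $V$ be a set of size $n=\lceil1.2^k\rceil$, let
$\ell=\lfloor(k+1)/3\rfloor$, and let $I=V\times\{1,2,3\}$. For each $v\in V$,
partition $V-v$ into sets $H_{(v,1)},H_{(v,2)},H_{(v,3)}$ by placing each
element uniformly at random, all choices being independent. For $J\subseteq I$
put $H_J=\bigcap_{\alpha\in J}H_\alpha$, with $H_\varnothing=V$. With
probability tending to $1$ as $k\to\infty$, the following hold.
\begin{enumerate}[label=\rm(P\arabic*)]
\item If $\abs J\ge\ell$, then $\abs{H_J}<\ell$.
\item If $\abs J\le3$ and $J$ is not of the form $\{v\}\times\{1,2,3\}$, then
more than $3k$ elements of $V$ lie outside $\bigcup_{\alpha\in J}H_\alpha$.
\end{enumerate}
Indeed, $\ell$ given elements lie in $\ell$ given sets $H_\alpha$ with
probability at most $3^{-\ell^2}$. So (P1) fails with probability at most
$(3n^2/3^\ell)^\ell$, which tends to $0$ because $1.2^6<3$. For $J$ as in (P2),
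each of at least $n-3$ elements is left uncovered independently with
probability at least $2/9$. Chernoff's inequality bounds the probability of
failure for $J$ by $e^{-\Omega(n)}$, and there are $O(n^3)$ such sets $J$.

Fix partitions satisfying (P1) and (P2). For $Z\subseteq V$ and
$J\subseteq I$, define
\[
 c_J(Z)=k+1-\abs J+\abs{Z\setminus H_J},\qquad
 r(Z)=\min\Bigl\{\abs Z,\ \min_{\abs J<\ell}c_J(Z)\Bigr\}.
\]
Then $r(\varnothing)=0$, and adding an element increases $r$ by $0$ or $1$. We
check that $r$ is submodular. Let $Z,Z'\subseteq V$. If one of them, say $Z'$,
has $r(Z')=\abs{Z'}$, then it suffices to add the inequalities
$r(Z\cap Z')\le\abs{Z\cap Z'}$ and $r(Z\cup Z')\le r(Z)+\abs{Z'\setminus Z}$.
Otherwise $r(Z)=c_J(Z)$ and $r(Z')=c_{J'}(Z')$ with $\abs J,\abs{J'}<\ell$.
Since $H_{J\cup J'}=H_J\cap H_{J'}$ and
$H_{J\cap J'}\supseteq H_J\cup H_{J'}$, comparing the contributions of each
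element gives
\[
 c_{J\cup J'}(Z\cap Z')+c_{J\cap J'}(Z\cup Z')\le c_J(Z)+c_{J'}(Z').
\]
The second term on the left is at least $r(Z\cup Z')$. The first is at least
$r(Z\cap Z')$ if $\abs{J\cup J'}<\ell$. If $\abs{J\cup J'}\ge\ell$, then
$k+1-\abs{J\cup J'}\ge\ell>\abs{H_{J\cup J'}}$ by (P1), so the first term is at
least $\abs{Z\cap Z'}\ge r(Z\cap Z')$. Thus $r$ is the rank function of a
matroid $M$, and $r(V)\le c_\varnothing(V)=k+1$.

Say that $\alpha\in I$ \emph{fits} $Z$ if $\abs{Z\setminus H_\alpha}\le k$. If
$r(Z)\le k$, then $\abs Z\le k$, or $\abs{Z\setminus H_J}<\abs J<\ell$ for some
$J$. So either $Z\subseteq H_\alpha$ for some $\alpha$, or at least two indices
fit $Z$.

Suppose that $V=Z_1\cup Z_2\cup Z_3$ with $r(Z_i)\le k$ for each $i$. By (P2),
whenever $\alpha_i$ fits $Z_i$ for $i=1,2,3$, we have
$\{\alpha_1,\alpha_2,\alpha_3\}=\{v\}\times\{1,2,3\}$ for some $v$. Any two of
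these indices determine the third, so only one index fits each $Z_i$. Hence
$Z_i\subseteq H_{\alpha_i}$ for each $i$, and $v$ is not covered, a
contradiction. In particular $r(V)=k+1$, so the nonspanning sets are those of
rank at most $k$. Lemma~\ref{lem:cover}(a) gives $\bw(\lambda_M)>k$.

Finally, $r(H_\alpha)\le c_{\{\alpha\}}(H_\alpha)=k$ for all $\alpha$. So the
ground set of every proper minor $M'$ of $M$ is a union of three sets of rank
at most $k$ in $M$. As $\lambda_{M'}\le r$, Lemma~\ref{lem:cover}(b) gives
$\bw(\lambda_{M'})\le k$. Thus $M$ is an excluded minor with $n$ elements.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:matroid}(i) also applies to the branch-width of graphs. A
graph with a cycle of length at least two has the same branch-width as its
cycle matroid~\cite{HM,MT}. Any other graph has branch-width at most two, and
its cycle matroid has branch-width at most one. So for $k\ge1$, the cycle
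matroid of a minor-minimal graph of branch-width more than $k+1$ is an excluded
minor, and the graph has $O(k^5)$ edges.

We have not determined the exact exponents. There is, however, a cubic upper
bound for the elements that are needed merely because three small sets cover
all the others. This is the mechanism behind both of our constructions.

\begin{proposition}\label{prop:exposed}
Let $k\ge1$, and let $\cT$ be a tangle of order $k+1$ for the function $\rho$
of an isotropic system on $V$. There are at most $3\binom{k+2}{3}+1$ elements
$v$ such that $V-v$ is a union of three members of $\cT$.
\end{proposition}

\begin{proof}
We may assume that the field is infinite. It suffices to show that each
$X\in\cT$ contains at most $\binom{k+2}{3}$ such elements. Let $v\in X$ be one
of them, and cover $V-v$ by maximal members $A_1,A_2,A_3$ of $\cT$. By (T2),
none contains $v$. If $A_i\cap X$ were not free at $v$, then
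Lemma~\ref{lem:absorb} with $\tau=0$ would give a set $Y\subseteq X$ with
$v\in Y$ and $\rho(A_i\cup Y)\le k$. Then $A_i\cup Y\in\cT$, contrary to
maximality. So by Lemma~\ref{lem:rep}, the indicator function of $v$ is a
product of three members of $\cH$. These products span a space of dimension at
most $\binom{k+2}{3}$.
\end{proof}

\begin{problem}
Does every excluded pivot-minor for rank-width at most $k$ have $O(k^3)$
vertices?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Bouchet87}
A.~Bouchet.
Isotropic systems.
\emph{European J. Combin.}, 8:231--244, 1987.

\bibitem{Bouchet88}
A.~Bouchet.
Graphic presentations of isotropic systems.
\emph{J. Combin. Theory Ser. B}, 45:58--76, 1988.

\bibitem{GGRW}
J.~F. Geelen, A.~M.~H. Gerards, N.~Robertson, and G.~P. Whittle.
On the excluded minors for the matroids of branch-width $k$.
\emph{J. Combin. Theory Ser. B}, 88:261--265, 2003.

\bibitem{HM}
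I.~V. Hicks and N.~B. McMurray, Jr.
The branchwidth of graphs and their cycle matroids.
\emph{J. Combin. Theory Ser. B}, 97:681--692, 2007.

\bibitem{KW}
S.~Kratsch and M.~Wahlstr\"om.
Representative sets and irrelevant vertices: new tools for kernelization.
\emph{J. ACM}, 67(3), Article 16, 2020.

\bibitem{Lovasz}
L.~Lov\'asz.
Flats in matroids and geometric graphs.
In \emph{Combinatorial Surveys}, pages 45--86. Academic Press, 1977.

\bibitem{MT}
F.~Mazoit and S.~Thomass\'e.
Branchwidth of graphic matroids.
In \emph{Surveys in Combinatorics 2007}, pages 275--286. Cambridge University
Press, 2007.

\bibitem{Oum05}
S.~Oum.
Rank-width and vertex-minors.
\emph{J. Combin. Theory Ser. B}, 95:79--100, 2005.

\bibitem{Oum23}
S.~Oum.
Rank connectivity and pivot-minors of graphs.
\emph{European J. Combin.}, 108:103634, 2023. arXiv:2011.03205.

\bibitem{Oum26}
S.~Oum.
The excluded vertex-minors and pivot-minors for rank-width at most two.
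arXiv:2607.23101, 2026.

\bibitem{OS}
S.~Oum and P.~Seymour.
Approximating clique-width and branch-width.
\emph{J. Combin. Theory Ser. B}, 96:514--528, 2006.

\bibitem{Oxley}
J.~Oxley.
\emph{Matroid Theory}.
Oxford University Press, second edition, 2011.

\bibitem{Rado}
R.~Rado.
A theorem on independence relations.
\emph{Quart. J. Math. Oxford}, 13:83--89, 1942.

\bibitem{RS}
N.~Robertson and P.~D. Seymour.
Graph minors. X. Obstructions to tree-decomposition.
\emph{J. Combin. Theory Ser. B}, 52:153--190, 1991.

\bibitem{Seibt}
A.~Seibt.
Witnessing and guiding sets of tangles.
arXiv:2507.04394, 2025.

\end{thebibliography}
\end{document}
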